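\documentclass[abstracton,numbers=noendperiod]{scrartcl}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Zbar}{\overline{Z}}
\newcommand{\NC}{\NN_{C/\PP^{g-1}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Cliff}{Cliff}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
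\numberwithin{equation}{section}

\title{The codimension of the locus of canonical curves with non-stable normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that the canonical curves whose normal bundle is not stable form a
  subset of $\MM_g$ whose codimension grows linearly with $g$. In large genus
  this implies the conjecture of M.~Aprodu, G.~Farkas and A.~Ortega, and extends
  it to the general member of every subvariety of small codimension. For these
  curves we obtain a uniform gap between the slope of the normal bundle and the
  slopes of its subbundles, and we determine the maximal subbundles of small rank.
  The proof uses an auxiliary embedding of the curve in $\PP^5$.
\end{abstract}

\section{Introduction}

Let $C \subseteq \PP^{g-1}$ be a smooth complex canonical curve. Its twisted normal
bundle $\NC(-1)$ has rank $g-2$ and degree $6g-6$, so its slope is
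$6 + \frac{6}{g-2}$. Whether this bundle is stable depends on the geometry of $C$.
A tetragonal pencil, for example, produces a destabilizing subbundle once
$g \geq 6$ \cite[Proposition 3.2]{AFO16}. Aprodu, Farkas and Ortega predicted that
the general curve behaves well as soon as it has no such pencil.

\begin{conjecture}[{\cite[Conjecture 0.4]{AFO16}}]
  \label{conj:afo}
  For $g \geq 7$ and $C$ general, $\NC$ is stable.
\end{conjecture}

They proved this for every curve of genus $7$ and maximal Clifford index.
G.~Bruns \cite{Bru17} showed that in genus $8$ stability fails exactly on the
divisor of curves with a $\mathfrak{g}^2_7$. Coskun, Larson and Vogt \cite{CLV22}
proved semistability for the general curve of every genus $g \geq 7$, which gives
stability when $g \equiv 1, 3 \pmod 6$.

The results in genus $7$ and $8$ do more than confirm the conjecture: they describe
the locus $\mathcal{U}_g \subseteq \MM_g$ of non-hyperelliptic curves whose normal
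bundle is not stable. The question of which curves have unstable normal bundle in
higher genus is raised at the end of \cite{Bru17} and again in
\cite[Section 5]{CLV26}. Conjecture \ref{conj:afo} says that $\mathcal{U}_g$ has
codimension at least $1$, and we know of no stronger bound in the literature for any
large $g$. We determine the order of magnitude of this codimension.

\begin{theorem}
  \label{thm:main}
  Let $Z \subseteq \MM_g$ be an irreducible closed subvariety of codimension $c$,
  and assume $g \geq 1500(c+1)$. Then the general curve of $Z$ has stable normal
  bundle. Consequently, for all $g \geq 7$,
  \begin{equation*}
    \left\lfloor \frac{g}{1500} \right\rfloor \leq \codim(\mathcal{U}_g, \MM_g) \leq g - 6.
  \end{equation*}
\end{theorem}

The upper bound is the codimension of the tetragonal locus. The case $c = 0$ is
Conjecture \ref{conj:afo} for $g \geq 1500$. Nothing is assumed about $Z$ except its
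dimension. In large genus the theorem therefore applies to every divisor in $\MM_g$,
and to every component of small codimension of a Brill--Noether or Gieseker--Petri
locus.

Stability will follow from a stronger estimate. For an effective divisor $D$ on $C$,
let $F_D \subseteq \NC(-1)$ be the subbundle of normal directions pointing towards the
linear span of $D$.

\begin{theorem}
  \label{thm:gap}
  Let $Z$ be as in Theorem \ref{thm:main} and let $C$ be a general curve of $Z$.
  Every subbundle $F \subseteq \NC(-1)$ of rank $0 < r < g-2$ satisfies
  \begin{equation*}
    \deg(F) \leq \max\left\{ 2r,\ 6r - \frac{g}{200} \right\}.
  \end{equation*}
  For $r < g/800$ the maximal degree is $2r$, and it is attained exactly by the
  bundles $F_D$ with $\deg(D) = r$.
\end{theorem}

\begin{corollary}
  \label{cor:gauss}
  On such a curve the Gaussian map $\Phi_{\omega_C, L}$ is surjective for every line
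  bundle $L$ of degree at least $2g+1$.
\end{corollary}

For comparison, Bertram, Ein and Lazarsfeld \cite{BEL91} prove surjectivity for
$\Cliff(C) \geq 3$ and $\deg(L) \geq 4g+1-3\Cliff(C)$. On a general curve this
bound is about $5g/2$.

The proof runs as follows. A subbundle $F$ corresponds to a subbundle $S$ of
$\NC^\vee(1) \subseteq H^0(C,\omega_C) \otimes \OO_C$. Let $W$ be the space of
canonical forms spanned by the fibers of $S$. The corank $s$ of $S$ in
$W \otimes \OO_C$ is at least $2$. If $s = 2$, then $S$ is the twisted conormal bundle
of a projection of $C$, and Castelnuovo's bound controls its degree. If $s \geq 3$ and
$F$ is close to destabilizing, then in any suitable embedding $C \subseteq \PP^5$ the
bundle $\NN_{C/\PP^5}(-1)$ has many sections. In Section \ref{sec:criterion} we use
this to reduce the problem, for all ranks at once, to an upper bound for
$h^0(\NN_{C/\PP^5}(-1))$ in a single embedding.

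This bound tolerates an error proportional to $g$, and that is what lets us treat
special curves. In Section \ref{sec:attaching} we follow $h^0(\NN(-1))$ as rational
curves are attached to a curve in $\PP^5$. In Section \ref{sec:degeneration} we
degenerate inside the closure of $Z$, node by node. All but at most $2c$ of the nodes
can be placed freely, and each of the others costs only a bounded amount.

\begin{remark}
  The passage between the two embeddings uses the symmetry of sections of
  $C \times C$ vanishing doubly on the diagonal. This symmetry was applied to curves of
  large degree by Ein and Niu \cite{EN18} and by Du and Sun \cite[Section 6.1]{DS26}.
  Building curves from secant lines and secant rational normal curves is a standard
  technique, going back to \cite{Ser84, HH85}. Induction through the boundary of
  $\Mbar_g$ is familiar from the study of complete subvarieties; see
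  \cite{Dia87} and \cite[Section 8]{KS03}.
\end{remark}

\begin{remark}
  We have not optimized the constants. The theorems do not cover $g < 1500$, and they
  do not classify the curves in $\mathcal{U}_g$. It would be interesting to know whether
  the codimension equals $g-6$ for large $g$. Appendix \ref{sec:example} shows that
  $\mathcal{U}_g$ can contain curves of gonality greater than $g/4$.
\end{remark}

\section{A criterion for stability of the normal bundle}
\label{sec:criterion}

\subsection{Facts about subbundles of the conormal bundle}

We work over $\mathbb{C}$, and a subbundle is a saturated subsheaf. Let $C$ be a
canonical curve and put $V = H^0(C,\omega_C)$. The bundle $R = \NC^\vee(1)$ is the
kernel of the evaluation of first-order jets:
\begin{equation*}
  0 \rightarrow R \rightarrow V \otimes \OO_C \rightarrow \mathcal{P}^1(\omega_C) \rightarrow 0.
\end{equation*}
Its fiber at $p$ is $H^0(C,\omega_C(-2p))$. For a subspace $W \subseteq V$ put
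$R_W = R \cap (W \otimes \OO_C)$. This is a subbundle of rank $\max\{\dim W - 2, 0\}$,
since two independent forms have nonzero Wronskian.

Subbundles $F \subseteq \NC(-1)$ of rank $r$ correspond to their annihilators
$S \subseteq R$, of rank $\rho = g-2-r$. The annihilator of $F_D$ is $R_W$ with
$W = H^0(C,\omega_C(-D))$. For any vector bundle $S$ we put
\begin{equation*}
  \delta(S) = -\deg(S) - 6\rk(S).
\end{equation*}
This quantity is additive in exact sequences. If $S$ is the annihilator of $F$, then
\begin{equation}
  \label{eq:delta}
  \delta(S) = 6r + 6 - \deg(F).
\end{equation}

For a nonzero subbundle $S \subseteq R$, let $W \subseteq V$ be the smallest subspace
with $S \subseteq W \otimes \OO_C$, and put $s(S) = \dim W - \rk(S)$. Since
$S \subseteq R_W$, we have $s(S) \geq 2$, with equality if and only if $S = R_W$.

We also need invariants of a nodal, possibly disconnected, curve $X \subseteq \PP^5$
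with normal bundle $\NN_X$. Put
\begin{equation*}
  u(X) = -\chi(\OO_X(1)), \qquad y(X) = h^0(X, \NN_X(-1)).
\end{equation*}
If $X$ is connected of genus $g$, then $u(X) = g-1-\deg(X)$. Riemann--Roch gives
\begin{equation}
  \label{eq:h1}
  h^1(X, \NN_X(-1)) = y(X) + 2u(X).
\end{equation}
Finally, for a nonconstant map $\varphi\colon C \to \PP^2$ let $\NN'_\varphi$ be the
normal sheaf of $\varphi$ modulo torsion. It is a line bundle.

\begin{definition}
  \label{def:admissible}
  A smooth curve $C$ of genus $g \geq 1500$ is \emph{admissible} if
  \begin{enumerate}[label=(\alph*)]
  \item its gonality is at least $g/3$;
  \item it has no map of degree $2 \leq k \leq 2g-2$ onto a smooth curve of positive genus;
  \item $\deg(\NN'_\varphi) \geq 15g/4$ for every $\varphi\colon C \to \PP^2$ which is
    birational onto its image;
  \item it is isomorphic to a nondegenerate curve $X \subseteq \PP^5$ with
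    \begin{equation*}
      h^1(X,\OO_X(1)) \leq \frac{g}{20}, \qquad u(X) - y(X) \geq \frac{g}{200}.
    \end{equation*}
  \end{enumerate}
\end{definition}

The first three conditions will follow from standard dimension counts. Most of
Sections \ref{sec:attaching} and \ref{sec:degeneration} is devoted to the fourth.

\subsection{Comparison with an embedding in \texorpdfstring{$\PP^5$}{P5}}

For a line bundle $B$ on $C$, let $M_B$ be the kernel of
$H^0(C,B) \otimes \OO_C \to B$.

\begin{lemma}
  \label{lem:key}
  Embed $C$ as a nondegenerate curve $X \subseteq \PP^5$, and put $P = \OO_X(1)$ and
  $B = \omega_C \otimes P^{-1}$. Let $S \subseteq R$ be a nonzero subbundle with
  $\Hom(S, M_B) = 0$, and write $s = s(S)$. Then
  \begin{equation*}
    \delta(S) \geq (s-2)\,u(X) - y(X) + 6s.
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $W$ be the smallest subspace with $S \subseteq W \otimes \OO_C$, and let
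  $\rho = \rk(S)$. The quotient $E = (W \otimes \OO_C)/S$ is a vector bundle of rank $s$
  and degree $6\rho + \delta(S)$.

  A nonzero map $E \to B$ would induce a nonzero linear map $W \to H^0(C,B)$ carrying
  $S$ into $M_B$. By the minimality of $W$, the resulting map $S \to M_B$ would be
  nonzero. Hence $\Hom(E,B) = 0$. By Serre duality $H^1(C, E \otimes P) = 0$, so
  \begin{equation*}
    h^0(C, E \otimes P) = 6\rho + \delta(S) - s\,u(X).
  \end{equation*}
  Let $U \subseteq H^0(C,P)$ be the $6$-dimensional space of linear forms, and let
  $\mathcal{K}$ be the kernel of $W \otimes U \to H^0(C, E \otimes P)$. Since
  $\dim W = \rho + s$, we get
  \begin{equation*}
    \dim \mathcal{K} \geq 6s + s\,u(X) - \delta(S).
  \end{equation*}

  Let $\sum \omega_i \otimes x_i \in \mathcal{K}$. For every $p \in C$ the form
  $\sum x_i(p)\,\omega_i$ lies in the fiber $S_p$, so it vanishes doubly at $p$. As a
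  section of $\omega_C \boxtimes P$ on $C \times C$, our tensor therefore vanishes
  doubly along the diagonal. Now exchange the two factors: for every $q \in C$ the linear
  form $\sum \omega_i(q)\,x_i$ vanishes doubly at $q$. Thus $\mathcal{K}$ injects into
  \begin{equation*}
    H^0(X, \NN_X^\vee(1) \otimes \omega_X) = H^1(X, \NN_X(-1))^\vee.
  \end{equation*}
  By \eqref{eq:h1} we have $\dim \mathcal{K} \leq y(X) + 2u(X)$, and the lemma follows.
\end{proof}

The choice of $\PP^5$ matters here. Because $\dim U = 6$, the rank of $S$ cancels out
of the estimate.

\subsection{Conormal bundles of projections}

We now treat the case $s(S) = 2$.

\begin{proposition}
  \label{prop:projections}
  Let $C$ be admissible and let $W \subsetneq V$ with $\dim W \geq 3$. Let
  $F \subseteq \NC(-1)$ be the annihilator of $R_W$, of rank $r = g - \dim W$. If
  $\delta(R_W) < g/200 + 6$, then $\deg(F) \leq 2r$. In case of equality, $F = F_D$ for
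  an effective divisor $D$ of degree $r$.
\end{proposition}
\begin{proof}
  Write $\delta = \delta(R_W)$ and $\rho = \dim W - 2$. Let $D$ be the base divisor of
  $W$, of degree $\beta$, and put $L = \omega_C(-D)$, of degree $l = 2g-2-\beta$. Let
  $\varphi\colon C \to \PP^{\rho+1}$ be the map given by $W$, and let $\kappa$ be the
  degree of the zero divisor of $d\varphi$. The bundle $R_W$ is the kernel of
  $W \otimes \OO_C \to \mathcal{P}^1(L)$, and the cokernel of this map has length
  $\kappa$. Hence $-\deg(R_W) = 2l + 2g-2-\kappa$, that is,
  \begin{equation}
    \label{eq:degF}
    \deg(F) = 2\beta + \kappa.
  \end{equation}

  \emph{Step 1: $\varphi$ is birational onto its image.} Otherwise, by (a) and (b), it
  factors through a map $C \to \PP^1$ of degree at least $g/3$. Then $R_W$ is the pullback
  of a bundle of rank $\rho$ on $\PP^1$. That bundle has no sections, so its degree is at
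  most $-\rho$. This gives $\delta \geq \rho(g/3 - 6)$, contrary to the assumption.

  \emph{Step 2: $\rho \geq g/2$.} Let $p \in C$ be general. Evaluating forms at $p$ gives
  a nonzero map $R_W \to \OO_C$ with kernel $R_{W(-p)}$. This map vanishes doubly at $p$.
  Indeed, near the diagonal a local section of $R$ can be written as
  $x \mapsto (z-x)^2 f(x,z)\,dz$. It follows that $\deg(R_{W(-p)}) \geq \deg(R_W) + 2$.

  Project in this way from $\rho - 1$ general points of the curve. We arrive at a
  $3$-dimensional space $W'$ defining a map $\varphi'\colon C \to \PP^2$ with
  $\deg \varphi'^*\OO(1) \leq l - (\rho-1)$. It is birational onto its image by the
  trisecant lemma. Since $\NN'_{\varphi'} = R_{W'}^\vee \otimes \varphi'^*\OO(1)$,
  condition (c) gives
  \begin{equation*}
    \frac{15g}{4} \leq \big(6\rho + \delta - 2(\rho-1)\big) + \big(2g-2-(\rho-1)\big)
    = 2g + 1 + 3\rho + \delta.
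  \end{equation*}
  This implies $\rho \geq g/2$.

  \emph{Step 3: $r$ is small.} Let $\Gamma = \varphi(C)$, and write its arithmetic genus
  as $g + a$. A branch of multiplicity $n$ contributes at least $n-1$ to $a$, so
  $\kappa \leq a$. Castelnuovo's bound for integral nondegenerate curves
  \cite[Chapter 3]{Har82} states that
  \begin{equation*}
    g + a \leq m(l-1) - \binom{m+1}{2}\rho, \qquad m = \left\lfloor \frac{l-1}{\rho} \right\rfloor.
  \end{equation*}
  We have $l \geq 2\rho+2$ by Clifford's theorem and $l - 1 < 4\rho$ by Step 2. So $m$ is
  $2$ or $3$. Note that $2\beta + a = 3g - 4 - 2l + (g+a)$.

  If $m = 3$, then
  \begin{equation*}
    \deg(F) \leq 2\beta + a \leq 3g - 7 + l - 6\rho \leq 6r + 3 - g.
  \end{equation*}
  By \eqref{eq:delta} this means $\delta \geq g+3$, which is excluded. Hence $m = 2$ and
  \begin{equation}
    \label{eq:3r}
    \deg(F) \leq 2\beta + a \leq 3g - 6 - 3\rho = 3r.
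  \end{equation}
  Now \eqref{eq:delta} gives $\delta \geq 3r + 6$, and therefore $r < g/600$.

  \emph{Step 4: conclusion.} Riemann--Roch on $\Gamma$ gives
  \begin{equation*}
    h^0(\Gamma, \omega_\Gamma(-1)) \geq (g - r) - (l + 1 - g - a) = \beta + a - r + 1.
  \end{equation*}
  Sections of $\omega_\Gamma$ are differentials on $C$ with poles bounded by the
  conductor divisor $\mathfrak{c}$, and $\deg(\mathfrak{c}) \leq 2a$
  \cite[Chapter IV, \S3]{Ser88}. So $H^0(\Gamma, \omega_\Gamma(-1))$ injects into
  $H^0(C, \OO_C(D + \mathfrak{c}))$. By \eqref{eq:3r} we have
  \begin{equation*}
    \deg(D + \mathfrak{c}) \leq \beta + 2a \leq 6r < g/3,
  \end{equation*}
  so the latter space has dimension $1$ by (a). Hence $\beta + a \leq r$, and
  \eqref{eq:degF} gives $\deg(F) \leq 2\beta + a \leq 2r$.

  Equality forces $a = 0$ and $\beta = r$. By (a), the divisor $D$ then imposes $r$
  independent conditions on $V$. Thus $W = H^0(C, \omega_C(-D))$ and $F = F_D$.
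\end{proof}

\subsection{Stability for admissible curves}

\begin{theorem}
  \label{thm:admissible}
  The conclusions of Theorem \ref{thm:gap} hold for every admissible curve.
\end{theorem}
\begin{proof}
  Fix $X \subseteq \PP^5$ as in (d) and put $B = \omega_C \otimes \OO_X(-1)$. Then
  $h^0(C,B) \leq g/20$ and $u(X) > 0$.

  First, let $I \subseteq M_B$ be any nonzero subsheaf. Since $M_B$ has no sections, the
  general fiber of $I$ is a nonconstant subspace of $H^0(C,B)$. Its Pl\"ucker coordinates
  give at least two independent sections of $\det(I)^{-1}$. By (a) we get
  $-\deg(I) \geq g/3$, and hence
  \begin{equation}
    \label{eq:deltaI}
    \delta(I) \geq \frac{g}{3} - \frac{6g}{20} = \frac{g}{30} > \frac{g}{200} + 6.
  \end{equation}

  We claim that every subbundle $0 \neq S \subsetneq R$ with $\delta(S) < g/200 + 6$ has
  $s(S) = 2$. We argue by induction on $\rk(S)$. Suppose there is a nonzero map
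  $S \to M_B$. Its kernel $S'$ is a subbundle of smaller rank, and $\delta(S') < 0$ by
  \eqref{eq:deltaI}. In particular $S' \neq 0$, so $s(S') = 2$ by induction. But then
  Proposition \ref{prop:projections} and \eqref{eq:delta} give $\delta(S') > 0$, a
  contradiction. Hence $\Hom(S, M_B) = 0$ and Lemma \ref{lem:key} applies. If
  $s(S) \geq 3$, it gives
  \begin{equation*}
    \delta(S) \geq u(X) - y(X) + 18 \geq \frac{g}{200} + 18,
  \end{equation*}
  which is false. This proves the claim.

  Now let $F$ have rank $0 < r < g-2$ and $\deg(F) > 6r - g/200$. By \eqref{eq:delta} the
  claim applies to its annihilator. Proposition \ref{prop:projections} gives
  $\deg(F) \leq 2r$, with equality only if $F = F_D$ with $\deg(D) = r$.

  If $r < g/800$, then $2r > 6r - g/200$, so this argument covers all subbundles of rank
  $r$ and degree at least $2r$. Conversely, let $D$ be effective of degree $r$. Then $F_D$
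  has rank $r$ by (a), and degree at least $2r$ by \eqref{eq:degF}, whose derivation did
  not use the bound on $\delta$.
\end{proof}

\section{Attaching rational curves in \texorpdfstring{$\PP^5$}{P5}}
\label{sec:attaching}

\subsection{Lines, conics and quintics}

We call a nodal curve $X \subseteq \PP^5$ \emph{good} if it is nondegenerate and
$H^1(X, T_{\PP^5}|_X) = 0$.

\begin{lemma}
  \label{lem:nonspecial}
  Every smooth curve of genus $\gamma \geq 0$ is isomorphic to a good curve $X$ with
  \begin{equation*}
    h^1(X,\OO_X(1)) = 0, \qquad u(X) = -6, \qquad y(X) \leq 3\gamma + 12.
  \end{equation*}
\end{lemma}
\begin{proof}
  A general line bundle of degree $\gamma + 5$ is nonspecial and very ample. The image
  $X \subseteq \PP^5$ is good by the Euler sequence. The bundle $\NN_X(-1)$ is globally
  generated of rank $4$, so three general sections give an exact sequence
  \begin{equation*}
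    0 \rightarrow \OO_X^{\oplus 3} \rightarrow \NN_X(-1) \rightarrow \omega_X(2) \rightarrow 0.
  \end{equation*}
  Hence $h^1(X, \NN_X(-1)) \leq 3\gamma$, and we conclude by \eqref{eq:h1}.
\end{proof}

We say that a smooth curve $Q$ is \emph{attached} to $X$ along a finite set $\Sigma$ of
smooth points if $X \cap Q = \Sigma$ and the two curves have distinct tangent lines at
these points. We use three such constructions.
\begin{itemize}
\item \emph{Lines.} If $X$ is smooth, connected and nondegenerate, a general secant line
  is attached along two points.
\item \emph{Conics.} If $X$ contains no line, a conic can be attached along any two
  distinct smooth points $p, q$. Indeed, a general plane through $p$ and $q$ meets $X$ in
  finitely many points, and we take a general conic through $p$ and $q$ in this plane.
\item \emph{Quintics.} If $X$ is smooth, connected and nondegenerate, a rational normal
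  quintic can be attached along seven general points. To see this, take them to be the
  coordinate points and $(1:\dots:1)$. The rational normal curves through them are the
  curves $t \mapsto \big((t-a_0)^{-1} : \dots : (t-a_5)^{-1}\big)$. They form an irreducible
  family of dimension $4$, in which the tangent line at each of the seven points varies.
  At most one member passes through any further point, so the general member misses the
  rest of $X$.
\end{itemize}

\begin{lemma}
  \label{lem:table}
  Let $X$ be good and let $Q$ be attached to $X$ in one of these three ways. Then
  $X \cup Q$ is good, and the invariants change as follows.
  \begin{center}
    \begin{tabular}{lccc}
      \toprule
      $Q$ & change in $u$ & change in $h^1(\OO(1))$ & change in $y$ \\
      \midrule
      line & $0$ & $\leq 0$ & $\leq 4$ \\
      conic & $-1$ & $\leq 0$ & $\leq 5$ \\
      quintic & $+1$ & $\leq 1$ & $\leq 14$ \\
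      \bottomrule
    \end{tabular}
  \end{center}
\end{lemma}
\begin{proof}
  For a vector bundle $\mathcal{E}$ on $X \cup Q$ there is an exact sequence
  \begin{equation}
    \label{eq:restriction}
    0 \rightarrow \mathcal{E}|_Q(-\Sigma) \rightarrow \mathcal{E}
    \rightarrow \mathcal{E}|_X \rightarrow 0.
  \end{equation}
  Taking $\mathcal{E} = \OO(1)$ gives the changes in $u$ and $h^1(\OO(1))$. On
  $Q \cong \PP^1$ the bundle $T_{\PP^5}|_Q$ has splitting type $(2,1,1,1,1)$,
  $(3,3,2,2,2)$ or $(6,6,6,6,6)$, respectively. In each case
  $H^1(Q, T_{\PP^5}|_Q(-\Sigma)) = 0$, so $X \cup Q$ is good.

  The restrictions of $\NN_{X \cup Q}$ to $X$ and $Q$ contain $\NN_X$ and $\NN_Q$ with
  finite colength. Hence
  \begin{equation*}
    h^1(\NN_{X \cup Q}(-1)) \leq h^1(\NN_X(-1)) + h^1(\NN_Q(-1)(-\Sigma)).
  \end{equation*}
  The splitting type of $\NN_Q(-1)$ is $(0,0,0,0)$, $(2,0,0,0)$ or $(2,2,2,2)$. So the last
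  term equals $4$, $3$ or $16$, and \eqref{eq:h1} gives the bounds for $y$.
\end{proof}

\subsection{The effect of a general secant line}

A quintic raises $u$, as condition (d) requires, but it may raise $y$ by more. Secant
lines repair this.

\begin{lemma}
  \label{lem:secant}
  Let $X \subseteq \PP^5$ be smooth, connected and nondegenerate, with $y(X) > 6$ and
  $h^1(X, \NN_X(-1)) > 10$. Then a general secant line $\ell$ satisfies
  $y(X \cup \ell) \leq y(X) - 1$.
\end{lemma}
\begin{proof}
  For $p \in X$ let $T_p \subseteq \mathbb{C}^6$ be the cone over the tangent line. The
  fiber of $\NN_X(-1)$ at $p$ is $\mathbb{C}^6/T_p$. Curves are not secant defective, so
  $T_p \oplus T_{q} \oplus T_{q'} = \mathbb{C}^6$ for three general points.

  Let $\ell$ join general points $p$ and $q$, and put $N = \NN_{X \cup \ell}(-1)$. By
  \cite[Corollary 3.2]{HH85}, the restriction of $\NN_{X\cup\ell}$ to either component is
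  obtained from the normal bundle of that component by allowing simple poles at the nodes,
  in the direction of the other component. As $T_p \cap T_q = 0$, the splitting type of
  $N|_\ell$ is $(1,1,0,0)$. By \eqref{eq:restriction}, the restriction
  $H^0(N) \to H^0(N|_X)$ is therefore injective.

  \emph{Step 1: $H^0(N|_X) = H^0(\NN_X(-1))$.} Put
  $\Psi = H^0(X, \NN_X^\vee(1) \otimes \omega_X)$. After trivializing the fiber of
  $\omega_X$, the value $\psi_p$ of $\psi \in \Psi$ at $p$ is a linear form vanishing on
  $T_p$. The connecting map of
  \begin{equation*}
    0 \rightarrow \NN_X(-1) \rightarrow N|_X \rightarrow \mathbb{C}_p \oplus \mathbb{C}_q \rightarrow 0
  \end{equation*}
  takes values in $\Psi^\vee$. Up to scalars it sends the two generators to the functionals
  $\psi \mapsto \psi_p(q)$ and $\psi \mapsto \psi_q(p)$. We must show that these are
  independent. Both are nonzero, because $\Psi \neq 0$ and $X$ is nondegenerate.

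  Suppose they are proportional for general $(p,q)$. Then $\psi_q = 0$ implies
  $\psi_p(q) = 0$. Choose general points $q_1, \dots, q_4$. If $\psi$ vanishes at
  $q_1, \dots, q_{i-1}$, then $\psi_{q_i}$ vanishes on $T_{q_i}$ and on these $i-1$ points.
  So vanishing at all four points imposes at most $4+3+2+1 = 10$ conditions on $\Psi$. For
  such a $\psi$ and general $p$, the form $\psi_p$ vanishes on $T_p, q_1, \dots, q_4$, which
  span $\mathbb{C}^6$. Hence $\psi = 0$. This gives $\dim \Psi \leq 10$, contrary to the
  assumption.

  \emph{Step 2: if $v \in H^0(\NN_X(-1))$ extends to a section $\tilde{v}$ of $N$, then}
  \begin{equation}
    \label{eq:parallel}
    v(p) \equiv v(q) \mod T_p + T_q.
  \end{equation}
  Let $H$ be a linear form vanishing on $T_p + T_q$. Near $p$, trivialize $\OO(1)$ and
  choose a function $x$ which vanishes on $\ell$ and restricts to a local coordinate on $X$.
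  Since $H|_X$ vanishes doubly at $p$, there is a function $f$ such that $H - fx^2$ lies in
  the ideal of $X \cup \ell$. It has the same differential as $H$ along $\ell$. The same
  construction works near $q$. Hence the section $dH$ of $\NN_\ell^\vee(1)$ belongs to the
  subsheaf $N^\vee|_\ell$. Its pairing with $\tilde{v}$ is a regular function on $\ell$, so it
  is constant. Its values at $p$ and $q$ can be computed on $X$, and they are $H(v(p))$ and
  $H(v(q))$. This proves \eqref{eq:parallel}.

  \emph{Step 3: some section violates \eqref{eq:parallel}.} Suppose that all sections satisfy
  it for general $(p,q)$, and fix general points $q_1, q_2$. The condition $v(q_1) = 0$ has
  codimension at most $4$. It forces $v(q_2) \in (T_{q_1} + T_{q_2})/T_{q_2}$, so
  $v(q_2) = 0$ imposes at most $2$ further conditions. If $v$ vanishes at both points, then
  for general $p$ the vector $v(p)$ lies in $(T_p + T_{q_i})/T_p$ for $i = 1, 2$. These two
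  spaces meet only in $0$, so $v = 0$. This gives $y(X) \leq 6$, again a contradiction.

  Thus $H^0(N)$ is a proper subspace of $H^0(\NN_X(-1))$.
\end{proof}

\section{Curves in a subvariety of small codimension}
\label{sec:degeneration}

\subsection{Degenerations inside a subvariety}

Let $g \geq 2$, let $Z \subseteq \MM_g$ be an irreducible closed subvariety, and let
$\Zbar$ be its closure in $\Mbar_g$. The forgetful map $\Mbar_{g,n} \to \Mbar_g$ is flat as
a map of stacks, and its fibers over $\MM_g$ are irreducible. Hence the preimage
$\Zbar{}^{(n)} \subseteq \Mbar_{g,n}$ of $\Zbar$ is irreducible, and the smooth pointed
curves are dense in it.

\begin{lemma}
  \label{lem:open}
  Let $X \subseteq \PP^5$ be a connected good curve whose stable model lies in $\Zbar$. Then
  the general curve of $Z$ is isomorphic to a good curve $X'$ with
  \begin{equation*}
    u(X') = u(X), \qquad y(X') \leq y(X), \qquad h^1(\OO_{X'}(1)) \leq h^1(\OO_X(1)).
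  \end{equation*}
\end{lemma}
\begin{proof}
  Add $n$ marked points to make $X$ stable. We obtain a point of $\Zbar{}^{(n)}$. Since
  $H^1(X, T_{\PP^5}|_X) = 0$, the map $X \to \PP^5$ extends to the universal curve over an
  \'etale neighborhood of this point in $\Mbar_{g,n}$. After shrinking the neighborhood, all
  fibers are embedded as good curves, and they satisfy the stated bounds by semicontinuity.
  The image of the neighborhood contains a dense open subset of $\Zbar{}^{(n)}$, and the
  lemma follows.
\end{proof}

\begin{definition}
  Let $g \geq 3$. An irreducible closed subvariety $Z_1 \subseteq \MM_{g-1}$ is a
  \emph{free reduction} of $Z$ if it has the same codimension as $Z$ and the gluing map
  $\Mbar_{g-1,2} \to \Mbar_g$ sends $\Zbar{}_1^{(2)}$ into $\Zbar$.
\end{definition}

We use this notion as follows. Let $X$ be a connected nodal curve of genus $g$, and normalize
it at one nonseparating node. If the stable model of the resulting curve lies in $\Zbar_1$,
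then the stable model of $X$ lies in $\Zbar$.

The next lemma says that when no free reduction exists, the codimension drops.

\begin{lemma}
  \label{lem:dichotomy}
  Let $Z \subseteq \MM_g$ have codimension $c$, with $g \geq c + 3$, and assume that $Z$ has no
  free reduction. Then there are a gluing map $\prod_{i=1}^k \MM_{g_i,n_i} \to \Mbar_g$ creating
  $\nu$ nodes and an irreducible subvariety $T$ of its source which maps into $\Zbar$, with the
  following property. For $g_i \geq 2$ let $c_i$ be the codimension of the closure of the image
  of $T$ in $\MM_{g_i}$, and put $c_i = 0$ otherwise. Then $\sum g_i < g$, and
  $t = c - \sum c_i$ satisfies
  \begin{equation*}
    t \geq 1, \qquad k \leq \nu \leq t + 1.
  \end{equation*}
\end{lemma}
\begin{proof}
  By a theorem of Diaz, a complete subvariety of the moduli space of genus $g$ curves of compact
  type has codimension at least $g$ (\cite{Dia87}; see also \cite[Section 8]{KS03}). So $\Zbar$
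  meets the boundary divisor $\Delta_0$. As $\Delta_0$ is $\mathbb{Q}$-Cartier, any component $Z'$
  of $\Zbar \cap \Delta_0$ has dimension $3g - 4 - c$.

  Suppose the general curve of $Z'$ has $\nu$ nodes and $k$ components, of geometric genera
  $g_i$. Its dual graph contains a cycle, so $k \leq \nu$ and $\sum g_i < g$. The corresponding
  stratum of $\Mbar_g$ is a finite quotient of $\prod \MM_{g_i,n_i}$, which has dimension
  $3g-3-\nu$. Let $T$ be a component of the preimage of $Z'$ which dominates $Z'$. Its codimension
  is $c - \nu + 1$. Hence $\sum c_i \leq c - \nu + 1$, that is, $t \geq \nu - 1$.

  It remains to exclude $t = 0$. In that case $\nu = k = 1$ and $T \subseteq \MM_{g-1,2}$. Both $T$
  and the closure $Z_1$ of its image in $\MM_{g-1}$ have codimension $c$. So $T$ is dense in the
  irreducible variety $\Zbar{}_1^{(2)}$, and $Z_1$ is a free reduction of $Z$.
\end{proof}

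\subsection{Construction of the embedding}

\begin{proposition}
  \label{prop:embedding}
  Let $g \geq 2$ and let $Z \subseteq \MM_g$ be an irreducible closed subvariety of codimension
  $c$. The general curve of $Z$ is isomorphic to a good curve $X \subseteq \PP^5$ with
  \begin{equation}
    \label{eq:bounds}
    h^1(\OO_X(1)) \leq \frac{g}{20}, \qquad g - 20\,u(X) \leq 202c + 141, \qquad y(X) \leq 56c + 32.
  \end{equation}
\end{proposition}
\begin{proof}
  We use induction on $g$. By Lemma \ref{lem:nonspecial}, every curve of genus $0$ or $1$ has a
  good embedding satisfying \eqref{eq:bounds} with $c = 0$.

  Choose a chain $Z = Z_0, Z_1, \dots, Z_m$ of maximal length in which each term is a free
  reduction of the preceding one. Then $Z_m \subseteq \MM_{g'}$ has codimension $c$, where
  $g' = g - m \geq 2$.

  \emph{Step 1: the general curve of $Z_m$ is isomorphic to a good curve $Y$ with}
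  \begin{equation}
    \label{eq:bounds-start}
    h^1(\OO_Y(1)) \leq \frac{g'}{20}, \qquad g' - 20\,u(Y) \leq 202c + 122, \qquad y(Y) \leq 56c + 18.
  \end{equation}
  If $g' \leq c + 2$, this follows from Lemma \ref{lem:nonspecial}. Otherwise we apply Lemma
  \ref{lem:dichotomy} to $Z_m$ and take a general point of $T$. It consists of pointed curves
  $C_1, \dots, C_k$, and each $C_i$ of genus at least $2$ is general in a subvariety of
  codimension $c_i$. By induction, $C_i$ is isomorphic to a good curve $X_i$ satisfying
  \eqref{eq:bounds} for $(g_i, c_i)$.

  Move the $X_i$ by general projectivities, so that they are disjoint. For each of the $\nu$
  nodes in turn, attach a conic along the two corresponding marked points. The result is a
  connected good curve $Y'$ whose stable model lies in $\Zbar_m$. We have
  $\sum g_i \leq g' \leq \sum g_i + \nu$, as well as $k \leq t+1$ and $\nu \leq 2t$. Lemma
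  \ref{lem:table} therefore gives $h^1(\OO_{Y'}(1)) \leq g'/20$ and
  \begin{align*}
    g' - 20\,u(Y') &\leq 202(c-t) + 141k + 21\nu \leq 202c + 141 - 19t, \\
    y(Y') &\leq 56(c-t) + 32k + 5\nu \leq 56c + 32 - 14t.
  \end{align*}
  Since $t \geq 1$, Lemma \ref{lem:open} yields \eqref{eq:bounds-start}.

  \emph{Step 2: from $Z_m$ back to $Z$.} Suppose a curve of $Z_i$ is embedded as a good curve
  $X$. If $i \geq 1$ we can attach a general secant line, and the stable model of the union lies
  in $\Zbar_{i-1}$. If $i \geq 6$ we can attach a quintic. The stable model of that union lies in
  $\Zbar_{i-6}$, as we see by normalizing six of its seven nodes one at a time. Lemma
  \ref{lem:open} then embeds the general curve of $Z_{i-1}$ or $Z_{i-6}$, respectively. We call
  these operations a \emph{line move} and a \emph{quintic move}.

  Write $m = 20j + j'$ with $0 \leq j' \leq 19$. Starting from $Y$, perform $j$ rounds, each
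  consisting of one quintic move followed by $14$ line moves. Then perform $j'$ further line
  moves. We end with a good embedding of the general curve of $Z$. By Lemma \ref{lem:table}, the
  invariant $u$ has increased by $j$ and $h^1(\OO(1))$ by at most $j$. Together with
  \eqref{eq:bounds-start}, this gives the first two bounds in \eqref{eq:bounds}.

  For the third, put $y_0 = y(Y)$. We claim that a line move in this process replaces $y$ by a
  number which is at most $\max\{y - 1,\ y_0 + 14\}$. If $y \leq y_0 + 10$, this follows from
  Lemma \ref{lem:table}. So let $y > y_0 + 10$, and let $X$ be the current curve. We have
  $u(X) \geq u(Y)$, and $y_0 + 2u(Y) \geq 0$ by \eqref{eq:h1}. Hence
  \begin{equation*}
    h^1(\NN_X(-1)) = y + 2u(X) \geq y - y_0 > 10,
  \end{equation*}
  and Lemma \ref{lem:secant} proves the claim.

  A quintic move raises $y$ by at most $14$. So the inequality $y \leq y_0 + 14$ holds at the end
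  of every round, and the last $j'$ line moves preserve it. With \eqref{eq:bounds-start} this is
  the third bound.
\end{proof}

\subsection{Stability of the normal bundle}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
  By Theorem \ref{thm:admissible} it suffices to show that the general curve of $Z$ is
  admissible. Since $c \leq g/1500 - 1$, we have $\dim Z > 11g/4 + 1$.

  Curves of gonality $k$ depend on at most $2g + 2k - 5$ moduli, which is less than $\dim Z$ for
  $k < g/3$. Covers of a given degree $k \geq 2$ of curves of positive genus depend on at most
  $2g-2$ moduli, by the Riemann--Hurwitz formula. Only finitely many degrees are involved, so (a)
  and (b) hold for the general curve of $Z$.

  For (c), note that $\deg \varphi^*\OO(1) \leq \deg(\NN'_\varphi)$. So the maps violating (c)
  form finitely many families, on each of which we may take $\deg(\NN'_\varphi)$ to be constant.
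  By the lemma of Arbarello and Cornalba (\cite{AC81}; see also \cite[Section 2]{CH98}), the
  images of a family of birational maps from smooth curves to $\PP^2$ depend on at most
  $h^0(\NN'_\varphi)$ parameters, where $\varphi$ is the general member. Here
  \begin{equation*}
    h^0(\NN'_\varphi) \leq \max\{ g,\ \deg(\NN'_\varphi) - g + 1 \} < \frac{11g}{4} + 1 < \dim Z,
  \end{equation*}
  so (c) holds as well.

  Finally, the curve $X$ of Proposition \ref{prop:embedding} satisfies
  \begin{equation*}
    u(X) - y(X) \geq \frac{g - 1322c - 781}{20}
    \geq \frac{1}{20}\left( \frac{178}{1500}\,g + 541 \right) > \frac{g}{200}.
  \end{equation*}
  This gives (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  By Theorem \ref{thm:gap}, every proper nonzero subbundle of $\NC(-1)$ has slope less than $6$.
  So $\NC$ is stable. Stability is an open condition, hence $\mathcal{U}_g$ is closed in the
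  non-hyperelliptic locus. A component of its closure of codimension $c$ must therefore satisfy
  $1500(c+1) > g$, which is the lower bound. The upper bound holds because $\mathcal{U}_g$ contains
  the tetragonal curves \cite[Proposition 3.2]{AFO16}, which depend on $2g+3$ moduli.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
  The Gaussian map is induced on global sections by the surjection in
  \begin{equation*}
    0 \rightarrow R \otimes L \rightarrow M_{\omega_C} \otimes L
    \rightarrow \omega_C^{\otimes 2} \otimes L \rightarrow 0.
  \end{equation*}
  The space $H^1(C, R \otimes L)$ is dual to $\Hom(L \otimes \omega_C^{-1}, \NC(-1))$. It vanishes,
  because $\deg(L \otimes \omega_C^{-1}) \geq 3$ while line subbundles of $\NC(-1)$ have degree at
  most $2$ by Theorem \ref{thm:gap}.
\end{proof}

\appendix
\section{Unstable normal bundles in large gonality}
\label{sec:example}

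Bruns \cite{Bru17} observed that a curve of genus $9$ can have unstable normal bundle without being
tetragonal. In fact no fixed lower bound on the gonality guarantees semistability.

\begin{example}
  Let $C_0$ be a general curve of genus $\gamma \geq 2$, and let $f\colon C \to C_0$ be a double
  cover of genus $g = 4\gamma + 1$. A map $C \to \PP^1$ which factors through $f$ has degree at least
  $\gamma + 2$. Any other has degree at least $g - 2\gamma + 1$, by the Castelnuovo--Severi
  inequality. So the gonality of $C$ exceeds $g/4$.

  Let $M$ be the kernel of the generically surjective map $V \otimes \OO_{C_0} \to f_*\omega_C$. It
  has rank $g-2$ and degree at least $-(g + 2\gamma - 3)$, and $f^*M$ is a subbundle of
  $M_{\omega_C}$. For degree reasons $f^*M \neq R$, so the map
  $f^*M \to M_{\omega_C}/R = \omega_C^{\otimes 2}$ is nonzero. It vanishes at the $2g - 4\gamma + 2$
  ramification points of $f$. Its kernel is therefore a subbundle of $R$ of rank $g-3$ and degree at
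  least $-(4g + 8\gamma - 12)$. The annihilator of this kernel is a line subbundle of $\NC(-1)$ of
  degree at least
  \begin{equation*}
    2g - 8\gamma + 6 = 8 > 6 + \frac{6}{g-2}.
  \end{equation*}
\end{example}

\end{document}
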